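\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcounter{statement}
\newtheorem{corollary}[statement]{Corollary}
\newtheorem{definition}[statement]{Definition}
\newtheorem{lemma}[statement]{Lemma}
\newtheorem{proposition}[statement]{Proposition}
\newtheorem{question}[statement]{Question}
\newtheorem{remark}[statement]{Remark}
\newtheorem{theorem}[statement]{Theorem}
\newtheorem*{theorem*}{Theorem}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[2]{\par\smallskip\textbf{Step #1:} \textit{#2}\par\smallskip}

\title[Failure of CSP for hyperbolic groups]{Failure of the congruence subgroup property for residually finite hyperbolic groups}
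\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the outer automorphism group of a residually finite word-hyperbolic group need not have the congruence subgroup property. Our first examples are torsion-free and one-ended. Their outer automorphism groups are virtually cyclic, and the congruence kernel can be virtually $\Z_p$ for any prime $p$. A second example has a congruence kernel containing a non-abelian free profinite group.
\end{abstract}

\maketitle

\section{Introduction}

The outer automorphism group of a finitely generated group $G$ acts, up to conjugation, on every finite characteristic quotient of $G$. The kernels of these actions have finite index, and the congruence subgroup problem asks whether every finite-index subgroup of $\Out(G)$ contains one of them.

For $G=\Z^n$ the answer is positive when $n\geqslant3$ \cite{BLS,Men} and negative when $n=2$. Ben-Ezra and Lubotzky extended the positive result to a large class of nilpotent groups \cite{BL22}, and showed that the answer is negative for free metabelian groups of ranks $2$ and $3$ \cite{BL18}. For negatively curved $G$ the known results are positive. Asada settled the free group of rank $2$ \cite{Asa}, even though its outer automorphism group is the same as that of $\Z^2$. The corresponding statement for mapping class groups of hyperbolic surfaces holds in genus at most $2$ \cite{DDH,Asa,Bog}. Wilton and Sisto proved that it would hold in every genus if all hyperbolic groups were residually finite \cite{WS}. That hypothesis has since been disproved \cite{OAI}, so residual finiteness has to be written into the general form of the problem.

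\begin{question}\label{q:main}
Does $\Out(G)$ have the congruence subgroup property for every residually finite hyperbolic group $G$?
\end{question}

We use the following terminology. Hats denote profinite completions.

\begin{definition}
A \emph{congruence subgroup} of $\Out(G)$ is a subgroup containing the kernel of $\Out(G)\to\Out(Q)$ for some finite characteristic quotient $Q$ of $G$. The \emph{congruence kernel} $C(G)$ is the kernel of the natural map $\widehat{\Out(G)}\to\Out(\widehat G)$. We say that $\Out(G)$ has the \emph{congruence subgroup property (CSP)} if all of its finite-index subgroups are congruence subgroups, or equivalently if $C(G)=1$.
\end{definition}

We answer Question \ref{q:main} negatively, in two ways. Theorem \ref{thm:cyclic} uses a splitting over an infinite cyclic subgroup, and Theorem \ref{thm:finite} uses a splitting over a finite subgroup. As far as we know, these are the first counterexamples. They do not decide the special cases of free groups and surface groups.

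\subsection{Dehn twists of one-ended groups}

The first theorem shows that CSP can fail when $\Out(G)$ is as small as an infinite group can be.

\begin{theorem}\label{thm:cyclic}
For every integer $q\geqslant2$ there are a torsion-free, one-ended, residually finite hyperbolic group $G$ and a Dehn twist $\tau\in\Out(G)$ such that $\langle\tau\rangle$ is infinite and of finite index in $\Out(G)$, and
\[
C(G)\cap\widehat{\langle\tau\rangle}=\prod_{p\mid q}\Z_p\ \leq\ \widehat\Z.
\]
In particular, $\langle\tau^q\rangle$ is a finite-index subgroup which is not a congruence subgroup.
\end{theorem}

The twist is performed along an element $u\in G$, and the proof determines the orders of $u$ in finite quotients.

\begin{corollary}\label{cor:orders}
The group $G$ of Theorem \ref{thm:cyclic} contains an element $u$ of infinite order such that the orders of $u$ in the finite quotients of $G$ are exactly the positive integers coprime to $q$.
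\end{corollary}

\subsection{Twists along finite subgroups}

If torsion and infinitely many ends are allowed, the congruence kernel can be far from abelian, as it is for $\Z^2$.

\begin{theorem}\label{thm:finite}
There is a residually finite hyperbolic group $G$ such that $C(G)$ contains a non-abelian free profinite group.
\end{theorem}

Both theorems come from a triangle of complex geodesics in an arithmetic quotient of the complex $2$-ball. Its sides are paths on algebraic curves, so field automorphisms of $\C$ act on them as \'etale paths. The image of the triangle is a relation in the profinite completion of the lattice which does not come from the lattice itself. We attach a Coxeter group to the three geodesics to convert this relation into a commutation relation, and then into an element of a congruence kernel. The same Coxeter group supplies the finite quotients needed for residual finiteness.

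\subsection{Outline}

Section \ref{sec:criterion} reduces Theorem \ref{thm:cyclic} to finding a suitable hyperbolic group with two independent elements that are conjugate in every finite quotient.

Section \ref{sec:lattice} introduces the lattice and the three geodesics. Section \ref{sec:triangle} produces the profinite relation, which is Proposition \ref{prop:triangle}.

In Section \ref{sec:coxeter} we form semidirect products of the lattice with Coxeter groups. We prove that they are residually finite, and that two of them are hyperbolic. Theorem \ref{thm:cyclic} is proved in Section \ref{sec:pf1}, and Theorem \ref{thm:finite} in Section \ref{sec:pf2}.

\section{A criterion for failure of CSP}\label{sec:criterion}

Actions on trees are simplicial and without inversions, and finite groups count as virtually cyclic. Call a group \emph{rigid} if it is not virtually cyclic and it fixes a vertex whenever it acts on a tree with virtually cyclic edge stabilisers. That vertex is then unique. A rigid hyperbolic group has finite outer automorphism group, by work of Paulin, Rips and Bestvina--Feighn \cite{Pau,BF95}.

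\begin{lemma}\label{lmm:vertex}
Let $G$ act on a tree with virtually cyclic edge stabilisers. Suppose that a vertex stabiliser $R$ is rigid and hyperbolic, and that every infinite vertex stabiliser is conjugate to $R$. Then the classes of automorphisms which fix $R$ pointwise form a finite-index subgroup of $\Out(G)$.
\end{lemma}
\begin{proof}
Let $\varphi\in\Aut(G)$. The group $\varphi(R)$ is rigid, so after composing with an inner automorphism we have $\varphi(R)\leq R$. The rigid group $\varphi^{-1}(R)$ contains $R$, so it fixes the unique vertex fixed by $R$. Hence $\varphi(R)=R$. Uniqueness of that vertex also shows that $R$ is its own normaliser. Restriction therefore defines a homomorphism from $\Out(G)$ to the finite group $\Out(R)$, and its kernel is the subgroup in the statement.
\end{proof}

We need the following case of the Dehn filling theorem \cite[Theorem 1.1 and Corollary 1.2]{Osi}.

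\begin{theorem}\label{thm:filling}
Let $w_1,\dots,w_m$ generate pairwise non-conjugate maximal cyclic subgroups of a torsion-free hyperbolic group $G$, and let $g\in G\setminus\{1\}$. For all sufficiently large $n$, the group $G/\ncl{w_1^n,\dots,w_m^n}$ is hyperbolic, each $w_i$ has order $n$ in it, and $g$ has non-trivial image.
\end{theorem}

The criterion uses an observation that goes back to Higman \cite{Hig}: in a finite group, an element conjugate to its $q$-th power has order coprime to $q$.

\begin{lemma}\label{lmm:criterion}
Let $R$ be a torsion-free rigid hyperbolic group. Let $u_1,\dots,u_\ell$, with $\ell\geqslant2$, generate pairwise non-conjugate maximal cyclic subgroups of $R$. Assume that
\begin{enumerate}
\item\label{it:conj} $u_1$ and $u_2$ are conjugate in $\widehat R$;
\item\label{it:fill} for every $n\geqslant2$ the group $R_n=R/\ncl{u_1^n,\dots,u_\ell^n}$ is residually finite, $u_1$ and $u_2$ have order $n$ in it, and $\langle u_1\rangle$ meets its centre trivially.
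\end{enumerate}
For $q\geqslant2$ put
\[
G=\langle R,t\mid tu_1t^{-1}=u_2^q\rangle,
\]
and let $\tau$ be the automorphism which fixes $R$ pointwise and sends $t$ to $u_2t$. Then $G$, $\tau$ and $u=u_2$ satisfy the conclusions of Theorem \ref{thm:cyclic} and Corollary \ref{cor:orders}.
\end{lemma}
\begin{proof}
\step{1}{$G$ is torsion-free, hyperbolic and one-ended.}

An HNN extension of a torsion-free group is torsion-free. The subgroup $\langle u_1\rangle$ is malnormal in $R$, and each of its conjugates meets $\langle u_2^q\rangle$ trivially. So $G$ is hyperbolic by the combination theorem \cite{BF92,KM}.

Suppose $G$ acts on a tree with trivial edge stabilisers. Then $R$ fixes a vertex $v$. The element $u_2^q$ fixes both $v$ and $tv$, so $tv=v$. Thus $G$ has no free splitting, and it is one-ended by Stallings' theorem.

\step{2}{Finite quotients of $G$.}

Let $n\geqslant2$ be coprime to $q$, and put $G_n=G/\ncl{u_1^n,\dots,u_\ell^n}$. By (\ref{it:fill}), both $u_1$ and $u_2^q$ have order $n$ in $R_n$. So $G_n$ is an HNN extension of $R_n$ over a finite subgroup, and is therefore residually finite \cite{BT}. In particular $u_2$ has order $n$ in some finite quotient of $G$.

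Choose $w_1,\dots,w_m\in G$ as in Theorem \ref{thm:filling}, such that each $u_i$ is conjugate to a power of some $w_j$. Then $G/\ncl{w_1^n,\dots,w_m^n}$ is a quotient of $G_n$. So any given non-trivial element of $G$ survives in $G_n$ for all large $n$ coprime to $q$. Hence $G$ is residually finite.

In every finite quotient of $G$, the element $u_1$ is conjugate to $u_2$ by (\ref{it:conj}), and to $u_2^q$ by the defining relation. So $u_2$ and $u_2^q$ have the same order, and this order is coprime to $q$. This gives the conclusion of Corollary \ref{cor:orders}.

\step{3}{$\langle\tau\rangle$ has finite index in $\Out(G)$.}

Consider the Bass--Serre tree of the HNN extension. The stabilisers of the edges at the base vertex are the $R$-conjugates of $\langle u_1\rangle$ and of $\langle u_2^q\rangle$. None of them contains $u_2$. So $u_2$ fixes only the base vertex, and $C_G(u_2)=C_R(u_2)=\langle u_2\rangle$. Centralisers of non-trivial elements of $G$ are cyclic, so $C_G(u_2^q)=\langle u_2\rangle$ too.

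If $\varphi\in\Aut(G)$ fixes $R$ pointwise, then $\varphi(t)t^{-1}$ commutes with $u_2^q$. So $\varphi$ is a power of $\tau$, and Lemma \ref{lmm:vertex} applies.

\step{4}{The congruence kernel.}

For $\lambda\in\widehat\Z$, the automorphism $\tau^\lambda$ of $\widehat G$ fixes $R$ pointwise and sends $t$ to $u_2^\lambda t$. If $\lambda\in\prod_{p\mid q}\Z_p$, then $u_2^\lambda=1$ by Step 2, and $\tau^\lambda$ is the identity.

Conversely, suppose that $\tau^\lambda$ is inner. Let $n\geqslant2$ be coprime to $q$. By (\ref{it:fill}) there is a finite quotient $P$ of $R_n$ in which $u_1$ and $u_2$ have order $n$ and $\langle u_1\rangle\cap Z(P)=1$. The virtually free group
\[
H=\langle P,t\mid tu_1t^{-1}=u_2^q\rangle
\]
is a $\tau$-invariant quotient of $G$. On $\widehat H$ the automorphism $\tau^\lambda$ agrees with $\tau^j$, where $j$ is an integer congruent to $\lambda$ modulo $n$. It is conjugation by some $y\in\widehat H$ which centralises $P$.

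In the profinite HNN extension $\widehat H$, if $y\notin P$ then $P\cap yPy^{-1}$ lies in a conjugate of the edge group $\langle u_1\rangle$ \cite[Section 7.1]{Rib}. Since $P$ is not cyclic, we conclude that $y\in Z(P)$. The equation $yty^{-1}=u_2^jt$ now holds in $H$, and gives $ty^{-1}t^{-1}\in P$. By Britton's lemma $y\in\langle u_1\rangle$. Hence $y=1$, and $n$ divides $j$.

So $\lambda$ is divisible by every integer coprime to $q$, which means that $\lambda\in\prod_{p\mid q}\Z_p$. In particular $\tau$ has infinite order in $\Out(G)$. Finally, the order of $\tau$ on a finite characteristic quotient of $G$ divides the order of $u_2$, so it is coprime to $q$. Therefore $\langle\tau^q\rangle$ is not a congruence subgroup.
\end{proof}

\section{Background on a complex hyperbolic lattice}\label{sec:lattice}

Let $\zeta=e^{2\pi i/8}$ and $\OO=\Z[\zeta]$. Give $V=\Q(\zeta)^3$, with standard basis $e_1,e_2,e_3$, the Hermitian form
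\[
h(e_i,e_i)=2,\qquad h(e_i,e_j)=-\sqrt2\quad(i\neq j).
\]
Its eigenvalues are $2+\sqrt2$, $2+\sqrt2$ and $2-2\sqrt2$. So $h$ has signature $(2,1)$, and it becomes positive definite under $\sqrt2\mapsto-\sqrt2$. In particular $h(v,v)\neq0$ for all non-zero $v\in V$. By the theorem of Borel and Harish-Chandra, $\SU(h,\OO)$ is a cocompact lattice in $\SU(2,1)$. It acts on the complex hyperbolic plane $\B$, the space of negative lines in $\C^3$.

Let $L_i\subset\B$ be the complex geodesic consisting of the lines orthogonal to $e_i$. For $\{i,j,k\}=\{1,2,3\}$ the span of $e_i,e_j$ is positive definite, so its orthogonal complement is a negative line $x_k$. Thus
\[
L_i\cap L_j=\{x_k\},\qquad x_k\notin L_k,\qquad \partial L_i\cap\partial L_j=\varnothing.
\]

For $N\geqslant3$, let $\Gamma$ be the kernel of reduction modulo $N$ on $\SU(h,\OO)$. It is torsion-free, so $X=\Gamma\backslash\B$ is a smooth projective surface. Let $\Delta_i$ be the stabiliser of the vector $e_i$ in $\Gamma$. This is a cocompact arithmetic lattice in $\SU(e_i^\perp)\cong\SU(1,1)$. So $D_i=\Delta_i\backslash L_i$ is a smooth projective curve with a morphism to $X$, and $\Delta_i$ is a quasiconvex surface subgroup of the hyperbolic group $\Gamma$.

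\begin{lemma}\label{lmm:free}
For sufficiently large $N$ we have $\langle\Delta_1,\Delta_2,\Delta_3\rangle=\Delta_1*\Delta_2*\Delta_3$.
\end{lemma}
\begin{proof}
Choose pairwise disjoint open neighbourhoods $U_i\subset\partial\B$ of the circles $\partial L_i$. The stabiliser of $e_i$ in $\SU(h,\OO)$ is discrete with limit set $\partial L_i$. So all but finitely many of its elements map $\partial\B\setminus U_i$ into $U_i$. For large $N$, none of the non-trivial exceptions lies in $\Gamma$, and the ping-pong lemma applies.
\end{proof}

We fix such an $N$. The vectors $e_i$ are distinct modulo $N$, so the set
\[
S=\Gamma e_1\sqcup\Gamma e_2\sqcup\Gamma e_3
\]
is a union of three different orbits. Elements of $\Gamma e_i$ are said to have \emph{type} $i$.

\begin{lemma}\label{lmm:stab}
No non-trivial element of $\Gamma$ fixes two distinct elements of $S$.
\end{lemma}
\begin{proof}
Suppose $v=\lambda w$ with $v,w\in S$. Both vectors are columns of invertible matrices over $\OO$, and $h(v,v)=h(w,w)$. So $\lambda\in\OO^\times$ and $\lambda\bar\lambda=1$, and $\lambda$ is a root of unity by Kronecker's theorem. Reducing modulo $N$ gives $\lambda\equiv1$, so $\lambda=1$.

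Distinct elements of $S$ therefore span a plane, which is non-degenerate because $h$ is anisotropic. A unitary map of determinant $1$ fixing such a plane pointwise is the identity.
\end{proof}

\begin{lemma}\label{lmm:closed}
The subsets $\Delta_i$ and $\Delta_i\Delta_j$ are closed in the profinite topology of $\Gamma$.
\end{lemma}
\begin{proof}
An element which fixes $e_i$ modulo every integer fixes $e_i$. So $\Delta_i$ is closed.

Let $i\neq j$, and let $\gamma\in\Gamma$ lie in the closure of $\Delta_i\Delta_j$. For each $m$ there is $\delta_m\in\Delta_i$ with $\delta_me_j\equiv\gamma e_j$ modulo $m!$. A subsequence converges to some $\delta\in\SU(h,\widehat\OO)$, which satisfies
\[
\delta e_i=e_i,\qquad\delta e_j=\gamma e_j,\qquad\delta\equiv1\pmod N.
\]
Define the cross product over $\widehat\OO\otimes\Q$ by $h(x,v\times w)=\det(x,v,w)$. It commutes with special unitary maps, so $\delta(e_i\times e_j)=e_i\times\gamma e_j$ lies in $V$. The vectors $e_i$, $e_j$ and $e=e_i\times e_j$ form a basis of $V$, since $\det(e,e_i,e_j)=h(e,e)\neq0$. So the entries of $\delta$ lie in $\Q(\zeta)\cap\widehat\OO=\OO$. Hence $\delta\in\Delta_i$ and $\delta^{-1}\gamma\in\Delta_j$.
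\end{proof}

Kazhdan proved that an arithmetic lattice defined in this way by a Hermitian form has a congruence subgroup with positive first Betti number \cite{Kaz}; see also \cite[Chapter VIII]{BW}. We use this in the following form.

\begin{lemma}\label{lmm:forms}
For any distinct $x,y\in\B$ there is a closed holomorphic $1$-form $\omega$ on $\B$, invariant under a finite-index subgroup of $\Gamma$, such that $\int_x^y\omega\neq0$.
\end{lemma}
\begin{proof}
By Kazhdan's theorem and Hodge theory, some finite cover of $X$ carries a non-zero holomorphic $1$-form. Its pullback to $\B$ is $d\Phi$ for a non-constant holomorphic function $\Phi$.

The function $\Phi$ is not constant on the sphere through $y$ centred at $x$, and the stabiliser of $x$ in $\SU(2,1)$ is transitive on that sphere. So the open set of $g\in\SU(2,1)$ with $\Phi(gx)\neq\Phi(gy)$ is non-empty. By real approximation it contains an element $g$ with entries in $\Q(\zeta)$. Such an element commensurates $\Gamma$, so we can take $\omega=d(\Phi\circ g)$.
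\end{proof}

\section{A profinite triangle}\label{sec:triangle}

Write $\overline\Delta_i$ for the closure of $\Delta_i$ in $\widehat\Gamma$. In this section we prove that these closures satisfy a relation, although the groups $\Delta_i$ generate a free product.

\begin{proposition}\label{prop:triangle}
There are elements $a_i\in\overline\Delta_i$ such that $a_1a_3=a_2$ and $a_1\notin\overline\Delta_3$.
\end{proposition}

\subsection{Galois action on paths}

We recall some standard facts about \'etale fundamental groupoids \cite[Expos\'es V and XII]{SGA}. Let $M$ be a connected smooth projective variety over $\C$. An \emph{\'etale path} $\alpha$ between points $m,m'$ of $M$ is a family of bijections $\alpha_Y\colon Y_m\to Y_{m'}$, one for each finite \'etale cover $Y\to M$, which is natural in $Y$.

Suppose that $M$, $m$ and $m'$ are defined over a finitely generated field $K\subset\C$. An automorphism $\sigma\in\Aut(\C/K)$ carries $Y$ to a conjugate cover $Y^\sigma$ of $M$, and carries the fibres over $m,m'$ to the corresponding fibres of $Y^\sigma$. It acts on \'etale paths by
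\[
(\sigma\alpha)_{Y^\sigma}=\sigma\circ\alpha_Y\circ\sigma^{-1}.
\]
This action commutes with concatenation, and with push-forward along morphisms defined over $K$. Any finite collection of varieties, morphisms and points is defined over a suitable $K$.

Now take $M=X$ and $x,y\in\B$. Associate to $\gamma\in\Gamma$ the projection of a path from $x$ to $\gamma y$. By the Riemann existence theorem, this extends to an identification of $\widehat\Gamma$ with the set of \'etale paths between the images of $x$ and $y$. Under these identifications, concatenation is multiplication. For $\sigma\in\Aut(\C/K)$ let
\[
d_\sigma(x,y)\in\widehat\Gamma
\]
be the image under $\sigma$ of the path labelled $1$. Compatibility with concatenation gives
\begin{equation}\label{eq:cocycle}
d_\sigma(x,y)\,d_\sigma(y,z)=d_\sigma(x,z).
\end{equation}
The same description applies to the curves $D_i$ and to finite covers of $X$. Compatibility with $D_i\to X$ gives
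\begin{equation}\label{eq:curve}
d_\sigma(x,y)\in\overline\Delta_i\qquad\text{for }x,y\in L_i,
\end{equation}
provided that this morphism and the images of $x,y$ in $D_i$ are defined over $K$.

The next proof is the Mordell--Weil argument for the injectivity part of Grothendieck's section conjecture \cite{Gro}.

\begin{lemma}\label{lmm:moved}
Let $x,y\in\B$ be distinct, and let $K$ be a finitely generated field over which $X$ and the images of $x,y$ are defined. Then $d_\sigma(x,y)\neq1$ for some $\sigma\in\Aut(\C/K)$.
\end{lemma}
\begin{proof}
Suppose not. This assumption is preserved when $K$ is enlarged. Take $\omega$ from Lemma \ref{lmm:forms}, and let $X'=\Gamma'\backslash\B$ be a finite cover of $X$ on which it is defined. Let
\[
J=H^0(X',\Omega^1)^*/\Lambda
\]
be the Albanese variety of $X'$, where $\Lambda$ is the period lattice. Normalise the Albanese map $X'\to J$ to send the image of $x$ to $0$. Enlarge $K$ so that all of these varieties, maps and points are defined over it.

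Since $\widehat{\Gamma'}\to\widehat\Gamma$ is injective, the path from $x$ to $y$ is invariant under $\Aut(\C/K)$ as an \'etale path in $X'$. So is its image in $J$. This image lifts to a path from $0$ to the functional $v=\int_x^y$, and $v\neq0$ by the choice of $\omega$.

Multiplication by $n$ is a finite \'etale cover $J\to J$ defined over $K$. On this cover our path transports $0$ to $v/n+\Lambda$. By invariance, the point $v/n+\Lambda$ is fixed by $\Aut(\C/K)$, so it lies in $J(K)$. Thus the image of $\Q v$ in $J$ is a divisible subgroup of $J(K)$.

The group $J(K)$ is finitely generated, by the Mordell--Weil theorem over finitely generated fields \cite{LN}. So this divisible subgroup is trivial, and $\Q v\subseteq\Lambda$. This is impossible, since $\Lambda$ is discrete and $v\neq0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:triangle}}

\begin{proof}
Let $r$ be the reflection $v\mapsto v-h(v,e_3)e_3$. It is unitary and integral, so it normalises $\Gamma$ and induces an automorphism of $X$. It commutes with $\Delta_3$, and its fixed set in $\B$ is $L_3$.

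Choose $K$ over which the following are defined: the morphisms $D_i\to X$, the automorphism induced by $r$, and the image of $x_k$ in $D_i$ for all $k\neq i$. For $\sigma\in\Aut(\C/K)$ put
\[
a_1=d_\sigma(x_3,x_2),\qquad a_3=d_\sigma(x_2,x_1),\qquad a_2=d_\sigma(x_3,x_1).
\]
Then $a_i\in\overline\Delta_i$ by (\ref{eq:curve}), and $a_1a_3=a_2$ by (\ref{eq:cocycle}).

Suppose that $a_1\in\overline\Delta_3$ for every $\sigma$. Since $rx_2=x_2$, compatibility with $r$ gives
\[
d_\sigma(rx_3,x_2)=ra_1r^{-1}=a_1=d_\sigma(x_3,x_2).
\]
By (\ref{eq:cocycle}) we get $d_\sigma(x_3,rx_3)=1$ for every $\sigma$. But $x_3\notin L_3$, so $rx_3\neq x_3$, and this contradicts Lemma \ref{lmm:moved}.
\end{proof}

\section{Coxeter extensions of the lattice}\label{sec:coxeter}

Call two elements of $S$ \emph{linked} if they equal $\gamma e_i$ and $\gamma e_j$ for some $\gamma\in\Gamma$ and $i\neq j$. Note that
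\begin{equation}\label{eq:linked}
\gamma e_i\text{ and }\delta e_j\text{ are linked}\iff\gamma^{-1}\delta\in\Delta_i\Delta_j\qquad(i\neq j).
\end{equation}

For $k\in\{2,3,\dots,\infty\}$, let $W_k$ be the Coxeter group with generators $s_v$, for $v\in S$, in which the order of $s_vs_w$ for $v\neq w$ is
\[
m(v,w)=\begin{cases}
2&\text{if $v,w$ are linked and one of them has type $3$,}\\
k&\text{if $v,w$ are linked and have types $1$ and $2$,}\\
\infty&\text{if $v,w$ are not linked.}
\end{cases}
\]
The lattice permutes the generators, and we define
\[
A_k=W_k\rtimes\Gamma.
\]
The groups $A_2$ and $A_\infty$ are graph-wreath products in the sense of Kropholler and Martino \cite{KrM}.

Put $s_i=s_{e_i}$ and $c=s_1s_2$. Then $A_k$ is generated by $\Gamma$ and $s_1,s_2,s_3$, and $s_i$ commutes with $\Delta_i$. For finite $k$ we have $A_k=A_\infty/\ncl{c^k}$.

We use the following facts about Coxeter groups \cite{Dav}. A subset of the generators generates the Coxeter group defined by the restricted matrix. Disjoint subsets generate subgroups with trivial intersection. Finitely generated Coxeter groups are linear, and hence residually finite.

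\subsection{Finite quotients}

The next argument is of the same kind as Cornulier's criterion for permutational wreath products \cite{Cor}.

\begin{proposition}\label{prop:rf}
The group $A_k$ is residually finite for every $k$.
\end{proposition}
\begin{proof}
Since $\Gamma$ is residually finite, it suffices to detect a non-trivial element $w\in W_k$. It is a word in the generators indexed by some finite set $S_0\subset S$.

Let $\Gamma'\triangleleft\Gamma$ have finite index, and put $\bar S=\Gamma'\backslash S$. Elements of $\bar S$ have well-defined types. Call two of them linked if they have linked lifts. The formula for $m$ then defines a Coxeter group $\overline W$ on the finite set $\bar S$, and there is a homomorphism
\[
A_k\to\overline W\rtimes(\Gamma/\Gamma').
\]
Its target is residually finite.

The images of $\gamma e_i$ and $\delta e_i$ are equal exactly when $\gamma^{-1}\delta\in\Delta_i\Gamma'$. For $i\neq j$, the images of $\gamma e_i$ and $\delta e_j$ are linked exactly when $\gamma^{-1}\delta\in\Delta_i\Delta_j\Gamma'$, by (\ref{eq:linked}). By Lemma \ref{lmm:closed} we can choose $\Gamma'$ so that $S_0$ injects into $\bar S$ and its unlinked pairs stay unlinked. Then $S_0$ and its image have the same Coxeter matrix, so $w$ has non-trivial image.
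\end{proof}

Fix elements $a_1,a_2,a_3$ as in Proposition \ref{prop:triangle}, and regard them as elements of $\widehat{A_k}$.

\begin{lemma}\label{lmm:z}
The element $z=a_1s_3a_1^{-1}$ of $\widehat{A_k}$ commutes with $s_1$ and with $s_2$.
\end{lemma}
\begin{proof}
By continuity, $a_i$ commutes with $s_i$. Both $a_1$ and $s_3$ commute with $s_1$, so $z$ does. Also $z=a_1a_3s_3a_3^{-1}a_1^{-1}=a_2s_3a_2^{-1}$, and both $a_2$ and $s_3$ commute with $s_2$.
\end{proof}

\subsection{Hyperbolicity and rigidity}

In this subsection $k\in\{2,\infty\}$, so that $W_k$ is right-angled. Let $\mathcal G_k$ be its defining graph, with vertex set $S$ and an edge whenever $m(v,w)=2$.

\begin{lemma}\label{lmm:cycles}
Every embedded cycle in $\mathcal G_2$ is one of the triangles $\gamma\{e_1,e_2,e_3\}$. The graph $\mathcal G_\infty$ is a forest.
\end{lemma}
\begin{proof}
Form the graph $\mathcal T$ on $S\sqcup\Gamma$ in which $\gamma$ is joined to $\gamma e_1$, $\gamma e_2$ and $\gamma e_3$. By Lemma \ref{lmm:free}, each of its components is a Bass--Serre tree of $\Delta_1*\Delta_2*\Delta_3$.

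An embedded cycle $v_0,v_1,\dots$ in $\mathcal G_2$ gives a closed walk $v_0,\gamma_0,v_1,\gamma_1,\dots$ in $\mathcal T$. The two neighbours of $v_j$ on this walk are joined by a path which avoids $v_j$. Since $\mathcal T$ is a forest, they are equal. So all the $\gamma_j$ coincide, which proves the first claim. The graph $\mathcal G_\infty$ is obtained from $\mathcal G_2$ by deleting one edge from every triangle.
\end{proof}

Let $\Sigma$ be the Davis complex of $W_k$. This is a simply connected cube complex of dimension at most $3$, whose $1$-skeleton is the Cayley graph of $W_k$. Each vertex link is the flag complex of $\mathcal G_k$. The group $A_k$ acts on $\Sigma$, with $W_k$ acting by translations and $\Gamma$ fixing the vertex $1$. The stabilisers are as follows.
\begin{itemize}
\item The vertex $w$ has stabiliser $w\Gamma w^{-1}$.
\item The edge $\{1,s_i\}$ has setwise stabiliser $\langle s_i\rangle\times\Delta_i$.
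\item A cube of dimension at least $2$ containing the vertex $1$ has as setwise stabiliser the finite group generated by its edge labels, by Lemma \ref{lmm:stab}.
\end{itemize}

Give every cube the metric of a regular hyperbolic cube of side $1$. By Lemma \ref{lmm:cycles}, each component of a link is either a metric tree or a union of convex spherical triangles glued at vertices in a tree-like pattern. So the links are CAT(1), and $\Sigma$ is CAT($-1$) \cite[Chapter II.5]{BH}.

We use the following case of Martin's combination theorem \cite{Mar}.

\begin{theorem}\label{thm:martin}
Let a group $A$ act by simplicial isometries on a piecewise hyperbolic CAT($-1$) simplicial complex, with a finite subcomplex as a strict fundamental domain. Suppose that the simplex stabilisers are hyperbolic, that the stabiliser of each simplex is quasiconvex in the stabilisers of its faces, and that the subsets with infinite pointwise stabiliser have uniformly bounded diameter. Then $A$ is hyperbolic.
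\end{theorem}

\begin{proposition}\label{prop:hyp}
The groups $A_2$ and $A_\infty$ are hyperbolic, and all of their finite-index subgroups are rigid.
\end{proposition}
\begin{proof}
\step{1}{Hyperbolicity.}

Subdivide $\Sigma$ barycentrically. Take the subcomplex spanned by the centres of the cubes which contain the vertex $1$ and have all their labels in $\{s_1,s_2,s_3\}$. Every simplex has a translate in this subcomplex. Its vertices lie in distinct orbits, because $A_k$ preserves types. So it is a finite strict fundamental domain.

Each simplex stabiliser is finite, or is conjugate to $\Gamma$, $\Delta_i$ or $\langle s_i\rangle\times\Delta_i$. These groups are hyperbolic, and the inclusions between them are quasiconvex.

The fixed set of an infinite subgroup is connected. It misses the interior of every cube of dimension at least $2$. By Lemma \ref{lmm:stab}, it cannot contain initial segments of two different edges at one vertex. So it lies in a single edge, and Theorem \ref{thm:martin} applies.

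\step{2}{Rigidity.}

First let $\Gamma'\leq\Gamma$ have finite index. It is the fundamental group of a closed orientable aspherical $4$-manifold. So $H_4(\Gamma')\neq0$, while $H_4$ vanishes on its subgroups of infinite index. By the Mayer--Vietoris sequence, $\Gamma'$ has no non-trivial splitting over a trivial or infinite cyclic group. As it is torsion-free and finitely generated, it is rigid.

Now let $R\leq A_k$ have finite index, and let it act on a tree with virtually cyclic edge stabilisers. For each vertex $w$ of $\Sigma$, the group $R\cap w\Gamma w^{-1}$ fixes a unique vertex $f(w)$ of the tree. The map $f$ is $R$-equivariant. If $w,w'$ are adjacent, then a closed hyperbolic surface group fixes both $f(w)$ and $f(w')$, so $f(w)=f(w')$. Thus $f$ is constant, and $R$ fixes its value.
\end{proof}

\begin{lemma}\label{lmm:elementary}
Let $E=\langle s_1,s_2\rangle\times\langle s_3\rangle\leq A_\infty$. If $g\in A_\infty$ and $g\langle c\rangle g^{-1}\cap\langle c\rangle\neq1$, then $g\in E$.
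\end{lemma}
\begin{proof}
The elements of $E$ are the vertices of an infinite strip of squares in $\Sigma$. The labels of these squares alternate between $\{s_1,s_3\}$ and $\{s_2,s_3\}$. The midline of the strip crosses the edges labelled $s_3$ at right angles, so it is a geodesic. It is the unique axis of every non-trivial power of $c$, and hence $g$ preserves it.

So $g$ permutes the squares of the strip, preserving their types. The group $\langle s_1,s_2\rangle$ is transitive on those labelled $\{s_1,s_3\}$, and the one containing $1$ has stabiliser $\langle s_1,s_3\rangle$. Therefore $g\in E$.
\end{proof}

\section{Proof of Theorem \ref{thm:cyclic}}\label{sec:pf1}

The element $z$ of Lemma \ref{lmm:z} makes the centraliser of $c$ in $\widehat{A_\infty}$ larger than the closure of its discrete centraliser. As in Minasyan's centraliser criterion \cite{Min}, this produces a failure of conjugacy separability in a finite-index subgroup, to which we apply Lemma \ref{lmm:criterion}.

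\begin{theorem*}[Theorem \ref{thm:cyclic}, restated]
For every $q\geqslant2$ there is a torsion-free, one-ended, residually finite hyperbolic group $G$ with a Dehn twist $\tau$ of infinite order, such that $\langle\tau\rangle$ has finite index in $\Out(G)$ and $C(G)\cap\widehat{\langle\tau\rangle}=\prod_{p\mid q}\Z_p$.
\end{theorem*}
\begin{proof}[Proof of Theorem \ref{thm:cyclic} and Corollary \ref{cor:orders}]
\step{1}{The group $R$.}

Since $a_1\notin\overline\Delta_3$, there is a finite-index $\Gamma'\triangleleft\Gamma$ such that the image of $a_1$ in $\Gamma/\Gamma'$ lies outside the image of $\Delta_3$. Put $\bar S=\Gamma'\backslash S$. Sending each generator $s_v$ to the basis vector indexed by the image $\bar v$ of $v$ gives a surjection onto a finite group,
\[
\psi\colon A_\infty\to(\Z/2)^{\bar S}\rtimes(\Gamma/\Gamma').
\]
Extend $\psi$ continuously to $\widehat{A_\infty}$. The group $\psi(E)$ is spanned by the basis vectors indexed by $\bar e_1,\bar e_2,\bar e_3$. On the other hand, $\psi(z)$ is the basis vector indexed by $a_1\bar e_3$, which has type $3$ and differs from $\bar e_3$. Hence
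\begin{equation}\label{eq:outside}
\psi(z)\notin\psi(E).
\end{equation}

Let $R$ be the kernel of $\psi$ in $A_\infty$. It is hyperbolic and rigid by Proposition \ref{prop:hyp}. A non-trivial element of finite order in $A_\infty$ lies in $W_\infty$, so it is conjugate to a product of distinct commuting generators. These generators have distinct types, so the element survives under $\psi$. Thus $R$ is torsion-free.

\step{2}{The elements $u_i$.}

The restriction of $\psi$ to $E$ is the abelianisation map, so $E\cap R=\langle c^2\rangle$. By Lemma \ref{lmm:elementary}, the element $u_1=c^2$ generates a maximal cyclic subgroup of $R$. Since $R$ is normal, so does every $A_\infty$-conjugate of $u_1$.

Choose $g\in A_\infty$ with $\psi(g)=\psi(z)$, and put $u_2=gu_1g^{-1}$. If some $x\in R$ conjugated $\langle u_2\rangle$ to $\langle u_1\rangle$, then $xg\in E$ by Lemma \ref{lmm:elementary}, contrary to (\ref{eq:outside}). So these two subgroups are not conjugate in $R$.

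The $A_\infty$-conjugates of $\langle u_1\rangle$ fall into finitely many $R$-conjugacy classes. Choose further conjugates $u_3,\dots,u_\ell$ of $u_1$ so that $\langle u_1\rangle,\dots,\langle u_\ell\rangle$ represent each class exactly once.

\step{3}{The hypotheses of Lemma \ref{lmm:criterion}.}

By Lemma \ref{lmm:z}, $z$ commutes with $u_1$. Hence
\[
u_2=(gz^{-1})\,u_1\,(gz^{-1})^{-1}.
\]
The element $gz^{-1}$ lies in the kernel of $\psi$ on $\widehat{A_\infty}$, which is $\widehat R$. This proves (\ref{it:conj}).

The normal closure of $u_1^n,\dots,u_\ell^n$ in $R$ is the normal closure of $c^{2n}$ in $A_\infty$. So $R_n$ is a subgroup of $A_{2n}$, and it is residually finite by Proposition \ref{prop:rf}. The element $c$ has order $2n$ in $A_{2n}$, so each $u_i$ has order $n$.

Finally, choose a non-trivial $\gamma\in\Gamma'\cap\Delta_3$. It lies in $R$, and by Lemma \ref{lmm:stab} the sets $\{e_1,e_2\}$ and $\{\gamma e_1,\gamma e_2\}$ are disjoint. So $\langle s_1,s_2\rangle$ meets its conjugate by $\gamma$ trivially in $A_{2n}$, and no non-trivial power of $u_1$ is central in $R_n$. This proves (\ref{it:fill}), and Lemma \ref{lmm:criterion} completes the proof.
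\end{proof}

\begin{remark}
By Theorem \ref{thm:filling}, for large $m$ the group $G/\ncl{u^{q^m}}$ is hyperbolic and $u$ is non-trivial in it. By Corollary \ref{cor:orders}, $u$ dies in all of its finite quotients. This recovers the existence of hyperbolic groups which are not residually finite, established in \cite{OAI}. We have not used that result.
\end{remark}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:pf2}

We now use $A_2$. There, Lemma \ref{lmm:z} gives an extra relation in the closure of the centraliser of an involution.

\begin{theorem*}[Theorem \ref{thm:finite}, restated]
There is a residually finite hyperbolic group $G$ such that $C(G)$ contains a non-abelian free profinite group.
\end{theorem*}
\begin{proof}
Identify $s_1$ with a transposition in the symmetric group $\Sym_3$, and put
\[
G=A_2*_{\langle s_1\rangle}\Sym_3.
\]
Amalgamation over a finite subgroup preserves hyperbolicity and residual finiteness \cite{BF92,Bau}. So $G$ has both properties, by Propositions \ref{prop:rf} and \ref{prop:hyp}.

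\step{1}{The centraliser of $s_1$.}

In the Bass--Serre tree of $G$, a transposition in $\Sym_3$ fixes only one of the three edges at the corresponding vertex. So $s_1$ fixes exactly one vertex of $A_2$-type, and $C_G(s_1)=C_{A_2}(s_1)$.

Suppose $w\gamma\in W_2\rtimes\Gamma$ commutes with $s_1$. Looking at the abelianisation of $W_2$ shows that $\gamma\in\Delta_1$. Then $w$ commutes with $s_1$, so it lies in the subgroup generated by the star of $e_1$ in $\mathcal G_2$. By Lemmas \ref{lmm:stab} and \ref{lmm:cycles}, the link of $e_1$ is the disjoint union of the edges $\delta\{e_2,e_3\}$ for $\delta\in\Delta_1$. Therefore
\[
C_G(s_1)=\langle s_1\rangle\times Y,\qquad\text{where}\quad Y=\Delta_1*\langle s_2,s_3\rangle\cong\Delta_1*(\Z/2)^2.
\]

\step{2}{$Y$ is a finite-index subgroup of $\Out(G)$.}

For $y\in C_G(s_1)$, let $\tau_y$ be the automorphism which fixes $A_2$ pointwise and sends each $f\in\Sym_3$ to $y^{-1}fy$. The map $y\mapsto\tau_y$ is a homomorphism.

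Suppose $\varphi\in\Aut(G)$ fixes $A_2$ pointwise. The finite group $\varphi(\Sym_3)$ is not conjugate into $A_2$, so it is conjugate to $\Sym_3$. All automorphisms of $\Sym_3$ are inner, so on $\Sym_3$ the map $\varphi$ is conjugation by an element of $G$. That element commutes with $s_1$, so $\varphi=\tau_y$ for some $y$. By Lemma \ref{lmm:vertex}, the image of $Y$ has finite index in $\Out(G)$.

Suppose $y\in Y$ and $\tau_y$ is conjugation by $x$. Then $x$ centralises $A_2$, so it lies in the centre of $C_G(s_1)$, which is $\langle s_1\rangle$. As $s_1$ is not central in $A_2$, we get $x=1$. So $y$ centralises $\Sym_3$, and must fix the unique vertex fixed by $\Sym_3$. Hence $y\in Y\cap\langle s_1\rangle=1$.

It follows that $\widehat Y$ is an open subgroup of $\widehat{\Out(G)}$.

\step{3}{The congruence kernel.}

Let $\mathcal K$ be the kernel of $\widehat Y\to\widehat{A_2}$. The automorphism of $\widehat G$ induced by $y\in\widehat Y$ depends only on the image of $y$ in $\widehat{A_2}$. So $\mathcal K\leq C(G)$.

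Lift $a_1$ to $\tilde a\in\widehat{\Delta_1}$. Then $\tilde a\neq1$, and by Lemma \ref{lmm:z} the commutator
\[
\kappa=[\tilde as_3\tilde a^{-1},s_2]\in\widehat Y
\]
lies in $\mathcal K$. Choose a finite quotient $Q$ of $\Delta_1$ in which $\tilde a$ survives. The image of $\kappa$ in the completion of $Q*(\Z/2)^2$ is a non-empty reduced word. It lies in the kernel $F$ of
\[
Q*(\Z/2)^2\to Q\times(\Z/2)^2,
\]
which is a non-abelian free group of finite index.

So the image of $\mathcal K$ meets $\widehat F$ in a non-trivial closed normal subgroup. Every such subgroup has an open subgroup which is non-abelian and free profinite \cite[Sections 8.6 and 8.7]{RZ}. Free profinite groups are projective, so this subgroup lifts to $\mathcal K$.
\end{proof}

\end{document}
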